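# Sparsistency for principal subspaces and the limits of semidefinite programming

Claude

*Autonomous unpublished manuscript*

**Abstract.** Convex relaxations can identify the variables on which a sparse principal subspace depends. The standard guarantee requires relevant and irrelevant variables to be almost uncorrelated, and a sample size at least quadratic in the sparsity. We determine how much of this is necessary. Suppose a $k$-dimensional principal subspace is spread evenly over $s$ of $p$ variables. We give a semidefinite program of size $O(p^2)$ that selects exactly these variables, and returns the oracle estimator, from $O(s^2\log p/k)$ observations. No condition on correlations is needed. We then prove, without any complexity assumption, that no semidefinite estimator of polynomial size can have the correct support at a smaller rate. This holds for $\log^2p\le s\le p^{1/2-\varepsilon}$ and dyadic $k$ that is bounded or between $s^\varepsilon$ and $s^{1-\varepsilon}$. More generally, the optimal sample size for programs of size $p^\ell$ has order $s^2\log p/(k\ell)$ for $3\le\ell\le\log p$, and up to $\ell\asymp s$ when $k$ is bounded.

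## 1. Introduction

Sparse principal components analysis (PCA) looks for a few directions of large variance that involve only a few variables. Its population target is the projector $\Pi$ onto the $k$ leading eigenvectors of a $p\times p$ covariance matrix $\Sigma$. When $\Pi$ has only $s$ nonzero rows, it can be estimated from far fewer than $p$ observations [Johnstone and Lu (2009), Vu and Lei (2013)]. An estimator is *sparsistent* if it finds exactly those rows with high probability.

Most of the theory concerns $k=1$ and spiked covariance matrices. There, exhaustive search is sparsistent with $n\asymp s\log p$ observations [Amini and Wainwright (2009)], while known polynomial time methods need roughly $s^2$ [Deshpande and Montanari (2016)]. Subexponential algorithms interpolate between these rates [d'Orsi et al. (2020), Ding et al. (2024)]. Evidence for the gap comes from the planted clique conjecture [Berthet and Rigollet (2013), Brennan and Bresler (2019)] and from the failure of particular relaxations [Krauthgamer, Nadler and Vilenchik (2015), Ma and Wigderson (2015), Potechin and Rajendran (2022)].

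For general $\Sigma$ and $k$, Lei and Vu (2015) proved sparsistency of the Fantope projection and selection (FPS) estimator of Vu et al. (2013). They exclude false positives under a limited correlation condition when $n\gtrsim s^2\log p$. Their leverage condition for exact recovery is $n\gtrsim s^2\log p/\tau$, where $\tau$ is the smallest nonzero diagonal entry of $\Pi$. Gu, Wang and Liu (2014) replace the correlation condition by lower bounds on individual entries of $\Pi$. Iterative methods for general $\Sigma$ are also analyzed at sample sizes of order at least $s^2$ [Wang, Lu and Liu (2014), Kumar et al. (2026)]. Lei and Vu asked whether efficient selection is possible in the range $\sqrt{n/\log p}\lesssim s\lesssim n/\log p$.

The first part of this paper shows that it is possible when $k$ is large. One semidefinite program (SDP) of size $O(p^2)$ is sparsistent as soon as $n\gtrsim s\log p/\tau$, with no restriction on correlations (Theorems 1 and 2). For balanced leverages, $\tau\asymp k/s$, this reads
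$$s\lesssim\sqrt{kn/\log p}.$$
The program is the first level of a hierarchy that trades size for observations.

The second part shows that this boundary cannot be crossed by changing the penalty or adding constraints (Theorem 3). The lower bound covers every SDP of a given size that maximizes a penalized covariance over a subset of the Fantope. It rules out even the absence of false positives. The two bounds agree up to constants in the ranges stated in the abstract (Theorem 4).

The lower bound builds on Lee, Raghavendra and Steurer (2015), who used matrix entropy and random restrictions to replace arbitrary semidefinite certificates by low-degree squares. Exponential size bounds are now known for constraint satisfaction [Kothari and Lin (2026)] and matching [OpenAI (2026)]. We also borrow the idea of truncating a planted model from pseudo-calibration [Barak et al. (2019), Hopkins et al. (2017)], which Brown-Cohen and Raghavendra (2020) applied to general linear programs. The quantitative statements needed here are proved from scratch.

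Section 2 sets up the model and the estimators. Sections 3 and 4 give the upper and lower bounds, Section 5 treats the case with no sparse truth, and Section 6 describes what remains open. Proofs are in the Appendix.

### Notation

For a matrix $N$, we write $\|N\|$, $\|N\|_F$, $\|N\|_\infty$ and $\|N\|_1$ for the spectral, Frobenius, entrywise maximum and entrywise $\ell_1$ norms. The trace inner product is $\langle\cdot,\cdot\rangle$. Submatrices are written $N_{TU}$, with $*$ standing for all indices, and $N^\circ$ is $N$ with its diagonal set to zero. For $H\succeq0$, let $\operatorname{supp}(H)=\{j:H_{jj}\ne0\}$. The Fantope is
$$\mathcal F^k=\{H:0\preceq H\preceq I,\ \operatorname{tr}H=k\}.$$
The positive constants $C,c$ may change from line to line.

## 2. Preliminaries

### 2.1. Sparse principal subspaces

Let $\lambda_1\ge\dots\ge\lambda_p\ge0$ be the eigenvalues of $\Sigma$, scaled so that $\lambda_1\le2$. Put $J=\operatorname{supp}(\Pi)$.

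**Condition 1 (SPS).** For some $\theta,\tau\in(0,1]$,
$$\lambda_k-\lambda_{k+1}\ge\theta,\qquad |J|\le s,\qquad \min_{j\in J}\Pi_{jj}\ge\tau .$$

The leverages $\Pi_{jj}$ sum to $k$, so $\tau\asymp k/s$ is the balanced case. Nothing more is assumed about $\Sigma_{JJ^c}$.

### 2.2. Input matrix accuracy

The rows of $X\in\mathbb R^{n\times p}$ are independent $N(0,\Sigma)$ vectors. Let $S=S(X)=X^TX/n$ and $W=S-\Sigma$. We measure the error by
$$\|W\|_{(\ell)}=\max_{|T|\le\ell}\|W_{TT}\|,\qquad \|W\|_{[\ell]}=\max_{1\le|T|\le\ell}\frac{\|W_{TT}\|_F}{\sqrt{|T|}},\qquad \omega=\max_j\|W_{J\cup\{j\},J\cup\{j\}}\|.$$

For independent standard normals $g_i$ and real weights $a_i$,
$$\mathbb P\Big\{\sum_i a_i(g_i^2-1)>2\|a\|_2\sqrt u+2\|a\|_\infty u\Big\}\le e^{-u}\tag{1}$$
[Boucheron, Lugosi and Massart (2013), Example 2.12]. Hence, for a fixed symmetric $N$, we have $|\langle W,N\rangle|\le4\|N\|_F(\sqrt{u/n}+u/n)$ with probability at least $1-2e^{-u}$. On a block $T$, use a net of size $e^{C|T|}$ for the spectral norm and one of size $e^{C|T|^2}$ for the Frobenius norm. A union bound over blocks gives
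$$\omega\le C\sqrt{\frac{s+\log p}n},\qquad \|W\|_{(\ell)}\le C\sqrt{\frac{\ell\log p}n},\qquad \|W\|_{[\ell]}\le C\sqrt{\frac{\ell+\log p}n}.\tag{2}$$
Each bound holds with probability at least $1-p^{-5}$, provided $n$ is at least $s+\log p$, $\ell\log p$ and $\ell(\ell+\log p)$, respectively.

### 2.3. Semidefinite estimators

Let $\mathcal Z$ be the intersection of the $r\times r$ positive semidefinite cone with an affine subspace. Let $H:\mathcal Z\to\mathcal F^k$ and $\operatorname{pen}:\mathcal Z\to[0,\infty)$ be affine maps. A *semidefinite estimator of size $r$* is $\widehat H=H(\widehat Z)$, where $\widehat Z$ attains
$$\Phi(S)=\sup_{Z\in\mathcal Z}\{\langle S,H(Z)\rangle-\operatorname{pen}(Z)\}.\tag{3}$$
The program may depend on $n,p,s,k$ and the model class, but not on the data. It need not be symmetric in the variables or efficiently constructible.

**Example 1.** FPS maximizes $\langle S,H\rangle-\rho\|H\|_1$ over $\mathcal F^k$. It has size $O(p^2)$, as do its constrained and elastic net versions. Sum-of-squares relaxations of degree $\ell$ have size $p^{O(\ell)}$.

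### 2.4. Lifted Fantope selection

Fix $2\le\ell\le s$ and put $\alpha=\ell/s$ and $\beta=\ell(\ell-1)/\{s(s-1)\}$, so that $\beta\ge\alpha^2/2$. Let $\mathcal K_\ell$ consist of the pairs $(H,z)\in\mathcal F^k\times[0,1]^p$ with the following two properties. First,
$$H\preceq\operatorname{Diag}(z),\qquad \|He_j\|^2\le z_jH_{jj}\quad\text{for all }j.\tag{4}$$
Second, there are a random set $T$ with $|T|\le\ell$ and a random matrix $0\preceq B\preceq I$ supported on $T\times T$ such that, for all $j$,
$$\mathbb P(j\in T)\le\alpha z_j,\quad \mathbb EB_{jj}=\alpha H_{jj},\quad \mathbb EB^\circ=\beta H^\circ,\quad \mathbb E\|B^\circ e_j\|^2\le\beta H_{jj}.\tag{5}$$
The *lifted Fantope selection* (LFS) estimator solves
$$\max_{(H,z)\in\mathcal K_\ell}\Big\{\langle S,H\rangle-\rho\sum_jz_j\Big\}.\tag{6}$$

Here $z_j$ relaxes the indicator that variable $j$ is selected, and $B$ imitates a random principal submatrix of $H$. Constraints like (4) appear in mixed-integer formulations of sparse PCA [Bertsimas, Cory-Wright and Pauphilet (2022), Cory-Wright and Pauphilet (2022)]. Averaging over small submatrices is familiar from the subexponential algorithms cited above.

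To write (6) as an SDP, use for each set $U$ the variables $w_U=\mathbb P(T=U)$ and $B_U=\mathbb E[B\,1_{T=U}]$, with $0\preceq B_U\preceq w_UI$. By Jensen's inequality, $B$ may be taken to be a function of $T$. The last constraint in (5) then becomes $\sum_U\|B_U^\circ e_j\|^2/w_U\le\beta H_{jj}$, which is second-order cone representable. Thus LFS is a semidefinite estimator of size at most $Cp^\ell$.

**Lemma 1 (Basic properties of $\mathcal K_\ell$).** *Every rank-$k$ projector with at most $s$ nonzero rows, paired with the indicator of its support, lies in $\mathcal K_\ell$. Moreover, let $(H,z)\in\mathcal K_\ell$ and $K\subseteq[p]$, and put $h=\operatorname{tr}H_{KK}$ and $m=\sum_{j\in K}z_j$. For every symmetric $N$,*
$$|\langle N_{KK},H_{KK}\rangle|\le5(s/\ell)\,\|N\|_{(\ell)}\,h,\tag{7}$$
$$|\langle N_{KK},H_{KK}\rangle|\le\|N\|_{(1)}\,h+\sqrt{2s/\ell}\,\|N\|_{[\ell]}\sqrt{hm}.\tag{8}$$

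The proof is in Section A.3.

## 3. Sparsistency

Let $\widehat\Pi$ be the *oracle estimator*: the projector onto the $k$ leading eigenvectors of $S_{JJ}$, padded with zeros. Put
$$\widehat\tau=\min_{j\in J}\widehat\Pi_{jj},\qquad \nu=\max_{j\notin J}\|\widehat\Pi Se_j\|.$$
We begin with a statement about an arbitrary symmetric input matrix.

**Theorem 1 (Deterministic support recovery).** *Assume (SPS) and $\omega\le\theta^2/32$. Set*
$$\xi=2\nu+2\omega+\sqrt{2s/\ell}\,\|W\|_{[\ell]}.$$
*One may instead set $\xi=2\nu$ if*
$$(s/\ell)\|W\|_{(\ell)}+\sqrt{s/\ell}\,\|W\|_{(2s)}\le\theta/20.\tag{9}$$
*If $\xi^2/\theta<\rho\le\theta\widehat\tau/4$, then $(\widehat\Pi,1_J)$ is the unique solution of (6), and $\operatorname{supp}(\widehat\Pi)=J$.*

An $\ell_1$ penalty biases the fit inside $J$, and correlated variables outside $J$ can enter to compensate. This is why Lei and Vu limit correlations. In (6), the constraint $H\preceq\operatorname{Diag}(z)$ forces $z_j=1$ on the support of any projector. On projectors the penalty therefore counts variables, and it does not bias the fit on a given support.

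**Theorem 2 (Sparsistency).** *Assume (SPS). There is a constant $C$, depending only on $\theta$, such that the following holds. Suppose either*

*(a) $n\ge\ell(\ell+\log p)$ and $\psi=s(1+\ell^{-1}\log p)$, or*

*(b) $n\ge Cs^2\ell^{-1}\log p$ and $\psi=k+\log p$.*

*If $C\psi/n\le\rho\le\theta\tau/16$, then with probability at least $1-p^{-2}$ the LFS estimator is unique, equals $\widehat\Pi$, and has support $J$.*

**Remark 1.** For $\ell=2$, part (a) needs $n\gtrsim s\log p/\tau$. This is smaller by a factor $s$ than the leverage condition of Lei and Vu. With balanced leverages it is $n\gtrsim s^2\log p/k$. At this sample size, the Frobenius bound of Vu et al. (2013) shows that FPS captures most of the subspace, but that bound allows entire directions to be lost.

**Remark 2.** Part (b) is better when some leverages are small. For $k=1$ it detects loadings of order $\sqrt{\log p/n}$. With $\ell=s$ and balanced leverages it gives $n\asymp s\log p$ for every $k$.

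## 4. Limits of semidefinite estimators

The next theorem says that a small program cannot confine its solution to $J$ unless some entry of $\Sigma-I$ is large, however large the spectral gap may be.

**Theorem 3 (Unavoidable false positives).** *For each $\varepsilon\in(0,1/2)$ there are $c>0$ and $p_0$ with the following property. Let*
$$p\ge p_0,\qquad s\le p^{1/2-\varepsilon},\qquad 1\le\ell\le cs,\qquad \max(4s,\ell\log p)\le n\le p.$$
*Let $\Sigma_0\succeq I/2$ be an $s\times s$ matrix with*
$$\|\Sigma_0-I\|_\infty\le c\sqrt{\frac{\log p}{\ell n}}.\tag{10}$$
*Draw $J$ uniformly among the $s$-subsets of $[p]$. Let $\Sigma$ equal $\Sigma_0$ on $J\times J$ and agree with the identity elsewhere. Then every semidefinite estimator of size at most $p^\ell$ satisfies*
$$\mathbb P\{\text{some solution of (3) has }\operatorname{supp}(\widehat H)\subseteq J\}\le p^{-c}.$$

The proof has two steps. A solution supported in $J$ would gain a definite amount if the columns in $J$ were slightly inflated. On the other hand, a small program restricted to $J$ cannot score noticeably more on the inflated columns than the full program scores on pure noise.

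**Remark 3.** By a union bound, Theorem 3 survives any data-dependent choice among $p^{c/2}$ programs, with failure bound $p^{-c/2}$. In particular, it covers cross-validation over a grid of penalties.

We now combine the bounds. Consider all $\Sigma$ satisfying (SPS) with $\theta=1/2$ and $\tau=k/(2s)$. Call a program *successful* if, for every such $\Sigma$, with probability at least $1/2$ it has a solution and all its solutions have support $J$. Let $n^*(\ell)$ be the least $n_0$ such that a successful program of size at most $p^\ell$ exists for every $n\ge n_0$.

**Theorem 4 (Optimal sample size).** *Fix $\varepsilon\in(0,1/2)$. Let $p$ be sufficiently large, let $\log^2p\le s\le p^{1/2-\varepsilon}$, let $k\in\{1,2,4,\dots\}$, and let $\ell\ge3$ be an integer. Suppose either*

*(i) $s^\varepsilon\le k\le s^{1-\varepsilon}$ and $\ell\le\log p$, or*

*(ii) $k\le1/\varepsilon$ and $\ell\le c_\varepsilon s$, for a sufficiently small $c_\varepsilon>0$.*

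*Then, with constants depending only on $\varepsilon$,*
$$n^*(\ell)\asymp\frac{s^2\log p}{k\,\ell}.$$

The hard instances are correlation matrices, so their diagonals carry no information about $J$. By Remark 2, the obstruction comes from the size of the program and not from a lack of information.

## 5. Agnostic inference

LFS also has an interpretation when (SPS) fails. Following Lei and Vu, we judge $H$ by its predictive covariance $\langle\Sigma,H\rangle$. Let $\Pi_{k,s}$ maximize this quantity among rank-$k$ projectors with at most $s$ nonzero rows. Let $\widehat H_s$ maximize $\langle S,H\rangle$ over $(H,z)\in\mathcal K_\ell$ with $\sum_jz_j\le s$.

**Theorem 5 (Persistence).** *For any $0\preceq\Sigma\preceq2I$, $k\le s$ and $n\ge\ell(\ell+\log p)$, with probability at least $1-p^{-2}$,*
$$\langle\Sigma,\widehat H_s\rangle\ge\langle\Sigma,\Pi_{k,s}\rangle-Cs\sqrt{\frac{k\,\min(k\log p,\ \ell+\log p)}{\ell n}}.$$

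For $\ell\le\log p$ the error is of order $s\sqrt{k\log p/(\ell n)}$. The corresponding bound stated by Lei and Vu is of order $ks\sqrt{\log p/n}$.

## 6. Discussion

In the settings of Theorem 4, semidefinite estimators of polynomial size select the relevant variables up to $s\asymp\sqrt{kn/\log p}$ and no further. Correlations between relevant and irrelevant variables cost only a constant factor. Increasing the size of the program from $p^{\ell}$ to $p^{t\ell}$ divides the required sample size by a factor of order $t$.

Two limitations remain. First, Theorem 3 concerns the support of a solution of (3). It does not cover thresholding of a dense solution, multistage procedures, or general polynomial time algorithms. Second, the bounds are not matched for all $(k,\ell)$. When $k$ grows more slowly than every power of $s$, our hard instances lose logarithmic factors. When both $k$ and $\ell$ greatly exceed $\log p$, the gap can be polynomial.

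## Appendix: Technical proofs

### A.1. Proofs of Theorems 1 and 2

#### A.1.1. Optimality of the oracle estimator

The matrix $\Sigma_{JJ}$ has leading projector $\Pi_{JJ}$ and, unless $|J|=k$, spectral gap at least $\theta$. Weyl's inequality and the Davis–Kahan theorem give
$$\lambda_k(S_{JJ})\ge\lambda_k-\omega,\qquad \|\widehat\Pi-\Pi\|\le2\omega/\theta\le\theta/16.\tag{11}$$

Take $(H,z)\in\mathcal K_\ell$ and put
$$K=J^c,\quad P=I-\widehat\Pi,\quad G=PHP,\quad d=\operatorname{tr}G=k-\langle\widehat\Pi,H\rangle,\quad m=\sum_{j\in K}z_j.$$
Then $G_{KK}=H_{KK}$, so $\operatorname{tr}H_{KK}\le d$. The two constraints in (4) yield
$$\widehat\tau\sum_{j\in J}(1-z_j)\le\langle\widehat\Pi,I-\operatorname{Diag}(z)\rangle\le d,\qquad \sum_{j\in K}\|He_j\|\le\sqrt{dm}.\tag{12}$$

Decompose
$$\langle S,H-\widehat\Pi\rangle=-\langle\widehat\Pi S\widehat\Pi,I-H\rangle+\langle\Sigma,G\rangle+2\langle\widehat\Pi SP,H\rangle+\langle W,G\rangle.$$
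The first term is at most $-(\lambda_k-\omega)d$. Since $\Sigma\preceq\lambda_{k+1}I+2\Pi$, (11) bounds the second by $(\lambda_{k+1}+\theta/128)d$. Column $j$ of $\widehat\Pi SP$ is zero for $j\in J$ and equals $\widehat\Pi Se_j$ otherwise. By (12), the third term is at most $2\nu\sqrt{dm}$. The last term satisfies
$$\langle W,G\rangle\le\omega d+2\langle W_{JK},G_{JK}\rangle+\langle W_{KK},H_{KK}\rangle.$$

Since $G_{JK}=P_{JJ}H_{JK}$, inequalities (12) and (8) give
$$2\langle W_{JK},G_{JK}\rangle+\langle W_{KK},H_{KK}\rangle\le\omega d+\big(2\omega+\sqrt{2s/\ell}\,\|W\|_{[\ell]}\big)\sqrt{dm}.\tag{13}$$

There is a second bound for the same quantity. Write $G=R^TR$. Apply Cauchy–Schwarz, and then (7) with $N=W_{*J}W_{J*}$:
$$\langle W_{JK},G_{JK}\rangle=\langle R_{*J},R_{*K}W_{KJ}\rangle\le\sqrt d\,\langle N_{KK},H_{KK}\rangle^{1/2}\le\sqrt{5s/\ell}\,\|W\|_{(2s)}\,d.$$
Together with (7) for $N=W$, this shows that the left side of (13) is at most $\theta d/4$ under (9).

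With either choice of $\xi$, we obtain
$$\langle S,H-\widehat\Pi\rangle\le-\tfrac23\theta d+\xi\sqrt{dm}\le-\tfrac5{12}\theta d+\xi^2m/\theta.$$
By (12), $\rho(|J|-\sum_jz_j)\le\theta d/4-\rho m$. The objective at $(H,z)$ minus the objective at the feasible point $(\widehat\Pi,1_J)$ is therefore at most
$$-\theta d/6-(\rho-\xi^2/\theta)m.$$
Any solution has $d=m=0$. Then $H=\widehat\Pi$, because $\|H-\widehat\Pi\|_F^2\le2d$, and $z=1_J$ by (12). Finally, $\widehat\tau\ge4\rho/\theta>0$. This proves Theorem 1. ∎

#### A.1.2. Verification for the sample covariance

In this subsection $C'$ depends only on $\theta$, and the constant $C$ of Theorem 2 is chosen large relative to it. In both cases, (2) gives $\omega\le\theta^2/32$. It suffices to show that $\xi^2\le C'\psi/n$ and $\widehat\tau\ge\tau/4$.

*Case (a).* For $j\notin J$ we have $\Pi\Sigma e_j=\Sigma\Pi e_j=0$. Hence $\nu\le\omega+2\|\widehat\Pi-\Pi\|\le5\omega/\theta$. Since $s+\log p\le\psi$, (2) gives $\xi^2\le C'\psi/n$. Also, by (11), $\sqrt{\widehat\tau}\ge\sqrt\tau-2\omega/\theta\ge\sqrt\tau/2$.

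*Case (b).* Here (2) implies (9), so we take $\xi=2\nu$. We use Gaussian concentration for spectral projectors, in the spirit of Koltchinskii and Lounici (2016).

Write $X=\Gamma\Sigma^{1/2}$ with $\Gamma$ standard Gaussian, and let $\mathcal G=\{\omega\le\theta^2/32\}$. Put $y_j=Se_j$ for $j\notin J$ and $y_j=(I-\Pi)e_j$ for $j\in J$. For a unit vector $u$ in the range of $\Pi$, consider $f(\Gamma)=u^T\widehat\Pi y_j$.

On $\mathcal G$, we have $\|X_{*,J\cup\{j\}}\|\le\sqrt{3n}$. So the corresponding block of $S$ is $C'n^{-1/2}$-Lipschitz in $\Gamma$ on $\mathcal G$. By Davis–Kahan, the same is true of $\widehat\Pi$ and of $f$.

The reflection $O=I-2\Pi$ commutes with $\Sigma$ and fixes the coordinates outside $J$. The map $\Gamma\mapsto\Gamma O$ preserves both $\mathcal G$ and the Gaussian law. It sends $S$ to $OSO$ and $\widehat\Pi$ to $O\widehat\Pi O$, so it changes the sign of $f$. Extend $f$ from $\mathcal G$ with the same Lipschitz constant, and antisymmetrize under this map. The extension has mean zero, so
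$$\mathbb P\{|f|>C'\sqrt{t/n},\ \mathcal G\}\le2e^{-t}.$$

Take a $1/2$-net of at most $5^k$ vectors $u$ and a union bound over $j$. Outside an additional event of probability $p^{-5}$,
$$\max_j\|\widehat\Pi y_j\|\le2\max_j\|\Pi\widehat\Pi y_j\|\le C'\sqrt{\psi/n},$$
where the first inequality uses (11). This bounds $\nu$. For $j\in J$,
$$\|\widehat\Pi e_j\|\ge\|\widehat\Pi\Pi e_j\|-\|\widehat\Pi y_j\|\ge\tfrac{15}{16}\sqrt\tau-C'\sqrt{\psi/n}\ge\sqrt\tau/2.$$
This proves Theorem 2. ∎

### A.2. Proof of Theorem 3

Throughout, $p$ is large in terms of $\varepsilon$, and $s\le p^{1/2-\varepsilon}$. Put
$$M=p^{\varepsilon/4},\qquad \eta=p^{-\varepsilon/2}.$$
Let $X^0$ be an $n\times p$ standard Gaussian matrix, independent of the uniformly random $s$-set $J$. Subscripts on data matrices select columns.

Let $2\le D\le s$, and let $Y$ be a random matrix with columns indexed by $J$ and an absolutely continuous law given $J$. We say that $Y$ is *$D$-dominated on an event $\mathcal E$* if
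$$\mathbb E[f(Y_T)1_{\mathcal E}\mid J]\le M^{|T|}\,\mathbb Ef(X^0_T)\tag{14}$$
for all $T\subseteq J$ with $|T|\le2D$ and all measurable $f\ge0$.

Let $\Phi_J$ be the supremum in (3) restricted to $\operatorname{supp}(H(Z))\subseteq J$. It depends only on the $J\times J$ block of its argument.

**Lemma 2 (Comparison with pure noise).** *Suppose the program has size at most $r$, where $r\ge p$ and $\eta^D\le r^{-12}$. Let $Y$ be $D$-dominated on $\mathcal E$. If $\mathbb P\{\Phi(S(X^0))\le t\}\ge p^{-\varepsilon/4}$, then*
$$\mathbb P\{\Phi_J(S(Y))>t+1/p,\ \mathcal E\}\le p^{-\varepsilon/4}.$$

We first deduce the theorem, and then prove the lemma.

#### A.2.1. A sparse solution forces a large value

Every $H\in\mathcal F^k$ with at most $s$ nonzero rows has $\|H\|_1\le s\sqrt k$. Add this constraint to the program. Solutions supported in $J$ remain solutions, and the new size is at most $r=p^{3\ell}$. If the new program is infeasible, there is nothing to prove.

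Let $S^0=S(X^0)$, and choose $t$ with
$$\mathbb P\{\Phi(S^0)<t\}\le p^{-\varepsilon/4}\le\mathbb P\{\Phi(S^0)\le t\}.$$
Couple $X$ to agree with $X^0$ outside $J$. Let $H_0$ be a measurable choice of subgradient of the convex function $\Phi$ at $S^0$. It is independent of $J$ and satisfies $\|H_0\|_1\le s\sqrt k$. By convexity,
$$\Phi(S)\ge\Phi(S^0)-2\|S-S^0\|_\infty\sum_{j\in J}\|H_0e_j\|_1.$$
The sum has mean at most $s^2\sqrt k/p\le p^{-2\varepsilon}\sqrt k$. By (1) and (10), $\|S-S^0\|_\infty\le C\sqrt{\log p/n}$ with probability at least $1-1/p$. Put $\delta=n^{-1/2}$. Markov's inequality now shows that, outside probability $3p^{-\varepsilon/4}$,
$$\Phi(S)\ge t-k\delta/64.$$

An $n\times s$ standard Gaussian matrix has least singular value at least $\sqrt n-\sqrt s-x$ with probability at least $1-e^{-x^2/2}$ [Davidson and Szarek (2001)]. Since $n\ge4s$ and $\Sigma_0\succeq I/2$, we get $S_{JJ}\succeq I/32$ outside probability $e^{-n/32}\le p^{-1/32}$.

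Set $Y=\sqrt{1+\delta}\,X_J$. On these events, any solution $\widehat H$ supported in $J$ gives
$$\Phi_J(S(Y))\ge\Phi(S)+\delta\langle S,\widehat H\rangle\ge t+k\delta/64>t+1/p.\tag{15}$$

#### A.2.2. The inflated columns are dominated

Take $D=\lceil72\ell/\varepsilon\rceil$. Then $\eta^D\le r^{-12}$, and $D\le s$ if $c$ is small.

Fix $T\subseteq J$ of size $1\le j\le2D$. Let $1+a_1,\dots,1+a_j$ be the eigenvalues of $(1+\delta)\Sigma_{TT}$, so that $a_i\ge-1/2$. Put $u=2j\log p$ and $\sigma^2=n\sum_ia_i^2$. By (10) and $n\ge\ell\log p$,
$$\sigma^2\le2j+8c^2j^2\ell^{-1}\log p\le\Big(\frac1{\log p}+C_\varepsilon c^2\Big)u,\qquad u\le C_\varepsilon n.$$

Let $\mathcal L_T$ be the likelihood ratio of $Y_T$ with respect to $X_T^0$. For independent $\chi^2_n$ variables $\chi_i^2$,
$$\log\mathcal L_T(Y_T)=\frac12\sum_i\{a_i\chi_i^2-n\log(1+a_i)\}\le\frac12\sum_ia_i(\chi_i^2-n)+\frac{\sigma^2}2.$$
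By (1), with probability at least $1-e^{-u}$ this is at most
$$\sigma\sqrt u+u\sigma/\sqrt n+\sigma^2/2.$$
For small $c$ and large $p$, this bound is at most $\varepsilon u/8=j\log M$.

Let $\mathcal E$ be the event that $\mathcal L_T(Y_T)\le M^{|T|}$ for all these $T$. A change of measure gives (14), and $\mathbb P(\mathcal E^c)\le\sum_{j\ge1}s^jp^{-2j}\le1/p$. By Lemma 2, the event (15) has probability at most $p^{-\varepsilon/4}+1/p$. Adding the exceptional probabilities proves Theorem 3. ∎

#### A.2.3. Auxiliary lemmas

For a function $f$ of the columns of $X^0$, write $f^R=\mathbb E[f\mid X_R^0]$. Its Hoeffding components are
$$f_T=\sum_{U\subseteq T}(-1)^{|T\setminus U|}f^U.$$
They are orthogonal, and $f^R=\sum_{T\subseteq R}f_T$. Integrating $f_T$ over any one column in $T$ gives zero. Let $\mathsf P_Df=\sum_{|T|\le D}f_T$.

All function norms refer to the law of $X^0$. For operator-valued functions, $L^2$ uses the Hilbert–Schmidt norm and $L^1$ uses the operator norm.

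We have $\|f_T\|_{L^1}\le2^{|T|}\|f\|_{L^1}$. Thus, if $f$ depends only on columns in $V\subseteq J$, summing (14) over $T\subseteq V$ with $|T|\le D$ gives
$$\mathbb E[\|\mathsf P_Df(Y)\|1_{\mathcal E}\mid J]\le\min\{(3M)^{|V|},(3Ms)^D\}\,\|f\|_{L^1}.\tag{16}$$

**Lemma 3 (Square roots after averaging).** *Let $A$ be an $r\times r$ matrix function of $X^0$ with $0\preceq A\preceq I$. Let $1\le L\le p/8$ be an integer and put $w=\lfloor p/(4L)\rfloor$. There are functions $F$ and $E\succeq0$ of the columns in $J$, depending also on $J$ and on auxiliary randomness, such that $A^J=F^*F+E$ and*
$$\mathbb E\operatorname{tr}E\le re^{-L},\qquad \mathbb E\sum_{U\subseteq J,\,|U|=j}\|F_U\|_{L^2}^2\le rL\binom{3L+j}j\Big(\frac sw\Big)^j\quad(j\ge0).$$
*The values of $F$ are operators from $\mathbb R^r$ to a Hilbert space.*

*Proof.* Order the columns uniformly at random. Let $R_u$ be the set of the first $u$ columns, and take $J=R_s$. We average out columns from the end of the order, in $L$ rounds. Each round sets aside a square and passes a smaller remainder to the next round.

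A round begins with a deterministic index $v$ and a function $0\preceq N\preceq I$ of the columns in $R_v$. This function depends on the order only through the positions after $v$. Initially $v=p$ and $N=A$. Put $\mu=\mathbb E\operatorname{tr}N/r$, where the expectation includes the order.

*Step 1: finding a smooth square root.* Let $\varphi(x)=x\log x$ and $h(u)=\mathbb E\operatorname{tr}\varphi(N^{R_u})$. Jensen's inequality gives $r\varphi(\mu)\le h(u)\le0$. So some deterministic $u\in(v-w,v]$ satisfies
$$h(u)-h(u-1)\le r\mu\log(1/\mu)/w.\tag{17}$$

The scalar inequality $a\log(a/b)-a+b\ge(\sqrt a-\sqrt b)^2$, applied in the eigenbases of two positive semidefinite matrices, gives
$$\operatorname{tr}(N_1\log N_1-N_1\log N_2-N_1+N_2)\ge\|N_1^{1/2}-N_2^{1/2}\|_F^2.$$
Take $N_1=N^{R_u}$ and $N_2=N^{R_{u-1}}$. Almost surely the range of $N_1$ lies in that of $N_2$, so the left side is finite. Its expectation is $h(u)-h(u-1)$.

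Let $G=N_1^{1/2}$, and let $i$ be the column in position $u$. Since $N_2^{1/2}$ does not depend on column $i$, the right side has mean at least $\mathbb E\sum_{T\ni i}\|G_T\|_{L^2}^2$. Given the later positions, $G$ is determined and $i$ is uniform in $R_u$. Therefore (17) implies
$$\frac wu\,\mathbb E\sum_T|T|\,\|G_T\|_{L^2}^2\le r\mu\log(1/\mu).\tag{18}$$

*Step 2: splitting the square.* Put $V=R_u\setminus R_{u-w}$ and
$$G'=\sum_{|T\cap V|\le3L}G_T,\qquad G''=G-G'.$$
If $T\cap V\ne T'\cap V$, then $G_T^*G_{T'}$ integrates to zero over the columns in $V$. Hence we have the exact identity
$$N^{R_{u-w}}=(G'^*G')^{R_{u-w}}+(G''^*G'')^{R_{u-w}}.$$
Set the first term aside. Begin the next round with the second term and with the index $u-w$. The second term lies between $0$ and $I$, and it depends on the order only through the positions after $u-w$.

Given the positions after $u$, the set $V$ is a uniform $w$-subset of $R_u$. By Markov's inequality and (18), the new value of $\mu$ is at most
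$$\min\{\mu,\ \mu\log(1/\mu)/(3L)\}.$$
Thus $\mu$ falls by a factor of at least $3$ in every round in which it exceeds $e^{-L}$. After $L$ rounds, $\mu\le e^{-L}$. At most $2wL\le p/2$ columns have been removed, and none of them lies in $J$.

*Step 3: collecting the squares.* Let $E$ be the conditional expectation of the final remainder given $X_J^0$. Let $G'_1,\dots,G'_L$ be the matrices $G'$ from the $L$ rounds, and define
$$F(x_J)y=\big(G'_a(x_J,\cdot)\,y\big)_{a\le L}.$$
This is an element of a direct sum of $L^2$ spaces in the columns outside $J$. Then $A^J=F^*F+E$.

A single round contributes to $\sum_{|U|=j}\|F_U\|_{L^2}^2$ the amount
$$\sum_T\|G_T\|_{L^2}^2\,1\{|T\cap V|\le3L,\ |T\cap J|=j\}.$$
Condition on the positions after $u$ and on the set $V\cup J$. The indicator vanishes unless $|T\cap(V\cup J)|\le3L+j$. Since $J$ is a uniform $s$-subset of $V\cup J$, the indicator has conditional mean at most $\binom{3L+j}j(s/w)^j$. Finally, $\sum_T\|G_T\|_{L^2}^2\le r$. Summing over the rounds completes the proof. ∎

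**Lemma 4 (Truncation nearly preserves positivity).** *Let $A$ be as in Lemma 3, and let $Y$ be $D$-dominated on $\mathcal E$. With $\lambda_-=\max(0,-\lambda_{\min})$,*
$$\mathbb E\big[\lambda_-\big(\mathsf P_DA^J(Y)\big)1_{\mathcal E}\big]\le rp\,\eta^D.$$

*Proof.* Apply Lemma 3 with $L=\lceil D\log p\rceil\le p/8$. Draw its auxiliary randomness independently of $(Y,\mathcal E)$ given $J$. Put $\gamma=p^{7\varepsilon/8}$ and
$$\Psi=\sum_{U\subseteq J}\gamma^{|U|}\|F_U\|_{L^2}.$$
Apply Cauchy–Schwarz with weights $(D/s)^{|U|}$, whose sum is at most $e^D$. This gives
$$\mathbb E\Psi^2\le e^DrL\sum_{j\ge0}\binom{3L+j}jx^j=e^DrL(1-x)^{-3L-1},\qquad x=\frac{\gamma^2s^2}{Dw}.$$
Since $w\ge p/(8L)$, we have $x\le16p^{-\varepsilon/4}\log p$. Hence $\mathbb E\Psi^2\le rLe^{2D}$ for large $p$.

We compare $\mathsf P_D(F^*F)$ with the positive semidefinite matrix $(\mathsf P_DF)^*(\mathsf P_DF)$. Expand both into terms indexed by pairs $U,U'\subseteq J$. The terms with $|U|+|U'|\le D$ agree.

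For any other pair, evaluate the term in either expansion at $Y$. Its expected norm on $\mathcal E$, given $J$ and the auxiliary randomness, is at most
$$(3M)^{|U|+|U'|}\|F_U\|_{L^2}\|F_{U'}\|_{L^2}.$$
This follows from (16) for the first expansion and from (14) for the second. The expected norm of the difference is therefore at most
$$2(3M/\gamma)^D\,\mathbb E\Psi^2\le2rL(3e^2p^{-5\varepsilon/8})^D\le2rL\eta^D.$$

By (16), the remainder $\mathsf P_DE(Y)$ contributes at most $(3Ms)^Dre^{-L}\le r\eta^D$. Since $2L+1\le p$, the lemma follows. ∎

The next lemma combines the standard factorization of semidefinite programs [Gouveia, Parrilo and Thomas (2013)] with a rescaling of the kind used by Briët, Dadush and Pokutta (2015).

**Lemma 5 (Bounded factorization).** *Let $\mathcal Z$ have size at most $r$. Let $q(x,Z)$ be Borel in $x$, affine in $Z$, nonnegative on $\mathcal Z$, and at most $b$ on a subset $\mathcal Z_0$. Then, for $Z\in\mathcal Z_0$,*
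$$q(x,Z)=\langle A(x),B(Z)\rangle,$$
*where the matrices have order at most $r+1$, $A$ is Borel, $0\preceq A\preceq I$, $B\succeq0$ and $\operatorname{tr}B\le(r+1)b$.*

*Proof.* Restrict to the range of a member of $\mathcal Z$ of maximal rank. Slater's condition then holds. Semidefinite duality gives $q(x,Z)=\langle A_0(x),Z\rangle+a(x)$ on $\mathcal Z$, with $A_0\succeq0$ and $a\ge0$. The choice of minimum norm is Borel. Put $A=A_0\oplus a$ and $B=Z\oplus1$.

Compress both families to the span of the ranges of $B(Z)$, $Z\in\mathcal Z_0$. Some finite average of these matrices is now positive definite, so the family $A(x)$ is bounded. Compress again to the span of the ranges of the $A(x)$. Neither compression changes the inner products.

Let $A_*$ maximize the determinant on the closed convex hull of the $A(x)$. First-order optimality gives $\operatorname{tr}(A_*^{-1}A(x))\le r+1$. Also $\langle A_*,B(Z)\rangle\le b$. Replace $A$ by $A_*^{-1/2}AA_*^{-1/2}/(r+1)$ and $B$ by $(r+1)A_*^{1/2}BA_*^{1/2}$. ∎

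*Proof of Lemma 2.* Shift the penalty and $t$ so that $\inf\operatorname{pen}=0$. Let
$$g(x)=1\{\Phi(S(x))\le t,\ \|S(x)\|_F\le p^2\}.$$
Since $\mathbb ES_{ij}(X^0)^2\le3$, the mean $\bar g=\mathbb Eg(X^0)$ is at least $p^{-\varepsilon/4}/2$. By (14), the event $\mathcal E\cap\{\|S(Y)\|_F>p^2\}$ has probability at most $p^{-3}$. We discard it.

If $\|S\|_F\le p^2$, then $|\langle S,H\rangle|\le p^3$ on $\mathcal F^k$. It follows that $t\ge-p^3$, and we may assume $t\le p^3$. Any $Z$ witnessing $\Phi_J(S(Y))>t$ then lies in $\mathcal Z_0=\{\operatorname{pen}\le2p^3\}$. Define
$$q_Z(x)=t+\operatorname{pen}(Z)-\langle S(x),H(Z)\rangle.$$
Lemma 5 applies to $gq_Z$ with $b=4p^3$.

If $Z\in\mathcal Z_0$ and $H(Z)$ is supported in $J$, then $q_Z$ depends only on the columns in $J$. Averaging over the other columns and truncating gives
$$\mathsf P_D(g^Jq_Z)=\langle\mathsf P_DA^J,B(Z)\rangle.\tag{19}$$
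Lemma 4 controls the right side. It remains to separate $g^J$ from $q_Z$ on the left.

Put $\kappa=3Ms/\sqrt p\le3p^{-3\varepsilon/4}\le\eta$. We have $\sum_T\|g_T\|_{L^2}^2\le1$ and $\mathbb P(T\subseteq J)\le(s/p)^{|T|}$. By Cauchy–Schwarz,
$$\mathbb E\sum_{T\subseteq J,\,|T|=j}(3M)^j\|g_T\|_{L^2}\le\kappa^j.\tag{20}$$
With (14), this gives $\mathbb E[|\mathsf P_{D-2}g^J(Y)-\bar g|1_{\mathcal E}]\le2\kappa$. So, outside a part of $\mathcal E$ of probability at most $24p^{-\varepsilon/2}$,
$$\mathsf P_{D-2}g^J(Y)\ge\bar g/2\ge1/p.\tag{21}$$

The function $q_Z$ is a linear combination of the functions $\phi\in\{1\}\cup\{S_{ij}:i,j\in J\}$. There are at most $p$ of them, and the coefficients have magnitude at most $3p^3$. Each $\phi$ depends on at most two columns and has $\|\phi\|_{L^2}\le2$. Hence
$$e_\phi:=\mathsf P_D(g^J\phi)-\phi\,\mathsf P_{D-2}g^J=\sum_{T\subseteq J,\,|T|\ge D-1}\mathsf P_D(g_T\phi).$$
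By (16) and (20),
$$\mathbb E[|e_\phi(Y)|1_{\mathcal E}]\le36M^2\kappa^{D-1}\le p\,\eta^D.$$

Now (19) shows that, simultaneously for all $Z\in\mathcal Z_0$ with $H(Z)$ supported in $J$,
$$q_Z(Y)\,\mathsf P_{D-2}g^J(Y)\ge-\Xi,$$
where
$$\Xi=3p^3\sum_\phi|e_\phi(Y)|+4p^3(r+1)\,\lambda_-\big(\mathsf P_DA^J(Y)\big).$$
By Lemma 4,
$$\mathbb E[\Xi1_{\mathcal E}]\le(3p^5+16r^2p^4)\eta^D\le19r^{-6}.$$

If $\Phi_J(S(Y))>t+1/p$, then some such $Z$ has $q_Z(Y)<-1/p$. Under (21) this forces $\Xi>p^{-2}$, which has probability at most $19p^{-4}$ on $\mathcal E$. The total probability is at most
$$p^{-3}+24p^{-\varepsilon/2}+19p^{-4}\le p^{-\varepsilon/4}.\qquad∎$$

### A.3. Other proofs

*Proof of Lemma 1.* Let $H$ be a projector with at most $s$ nonzero rows, and let $z$ be the indicator of its support. Then (4) holds, since $H\preceq\operatorname{Diag}(z)$ and $\|He_j\|^2=H_{jj}$. Enlarge the support to an $s$-set, draw a uniform $\ell$-subset of it, and let $T$ be the intersection of that subset with the support. The matrix $B=H_{TT}$, padded with zeros, satisfies (5).

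For (7) and (8), the diagonal contributes at most $\|N\|_{(1)}h$. The off-diagonal part equals $\beta^{-1}\mathbb E\langle N^\circ_{KK},B_{KK}\rangle$. Since $B\succeq0$ and $\|N^\circ\|_{(\ell)}\le2\|N\|_{(\ell)}$, its magnitude is at most $2(\alpha/\beta)\|N\|_{(\ell)}h$. Its magnitude is also at most
$$\beta^{-1}\|N\|_{[\ell]}\,\mathbb E\big[|T\cap K|^{1/2}\|B^\circ_{KK}\|_F\big]\le\beta^{-1}\|N\|_{[\ell]}\sqrt{\alpha m\cdot\beta h}.$$
Both claims follow from $\alpha/\beta\le2s/\ell$. ∎

*Proof of Theorem 4.* For the upper bound, use LFS at level $\ell-1$ with $\rho=\theta\tau/16$. Its size is at most $p^\ell$. Apply Theorem 2(a) in case (i), where $\ell(\ell+\log p)\le2s$. Apply Theorem 2(b) in case (ii).

For the lower bound, let $s'=2^m$ be the largest power of two not exceeding $s$. For large $p$, we have $k\le s'/2$. Given an injection $\iota$ of the finite field $\mathbb F_k$ (a single point if $k=1$) into $\mathbb F_2^m$, set
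$$U_{a,x}=(-1)^{a\cdot\iota(x)}/\sqrt{s'},\qquad a\in\mathbb F_2^m.$$
The columns of $U$ are orthonormal. So $\Pi_0=UU^T$ is a rank-$k$ projector with constant diagonal $k/s'$. We claim that $\iota$ can be chosen so that
$$\|\Pi_0^\circ\|_\infty\le C_\varepsilon\sqrt k/s.\tag{22}$$

In case (ii) any injection works, since every entry is at most $k/s'$ in magnitude.

In case (i) we use the dual BCH construction. Let $q=\lceil m/\log_2k\rceil\le1+1/\varepsilon$. Let $\iota(x)$ consist of the first $m$ bits of $(x,x^3,\dots,x^{2q-1})$ in a fixed basis over $\mathbb F_2$. An off-diagonal entry of $s'\Pi_0$ then has the form $\sum_x(-1)^{\operatorname{Tr}f(x)}$, where $f$ has odd degree at most $2q-1$. Weil's bound states that such a sum has magnitude at most $(\deg f-1)\sqrt k$ [Lidl and Niederreiter (1997), Theorem 5.38]. This proves (22).

Put $\Sigma_0=I+\Pi_0^\circ$ and embed it as in Theorem 3. The eigenvalues of $\Sigma$ are $2-k/s'$ with multiplicity $k$, followed by $1$ and $1-k/s'$. Its leading projector is the embedded $\Pi_0$. Thus $\Sigma$ belongs to the class, and $\Sigma_0\succeq I/2$.

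Take $n=\lfloor c's^2\log p/(k\ell)\rfloor$, with $c'$ small enough that (22) implies (10). Then $n\le p$. The remaining requirements are $n\ge\max(4s',\ell\log p)$ and $\ell\le cs'$. They hold in case (i) for large $p$, and in case (ii) when $c_\varepsilon$ is small.

By Theorem 3, each program of size at most $p^\ell$ has success probability at most $p^{-c}$ on average over $J$, and hence for some $J$. Therefore $n^*(\ell)>n$. ∎

*Proof of Theorem 5.* The projector $\Pi_{k,s}$ is feasible by Lemma 1. Hence
$$\langle\Sigma,\Pi_{k,s}-\widehat H_s\rangle\le\langle W,\widehat H_s-\Pi_{k,s}\rangle\le2\sup_H|\langle W,H\rangle|,$$
where the supremum is over the feasible set. Apply (7) and (8) with $K=[p]$, $h=k$ and $m\le s$, and then use (2). The diagonal term in (8) is absorbed because $k\ell\le s^2$. ∎

## References

Amini, A. and Wainwright, M. (2009). High-dimensional analysis of semidefinite relaxations for sparse principal components. *Ann. Statist.* 37.

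Barak, B., Hopkins, S., Kelner, J., Kothari, P., Moitra, A. and Potechin, A. (2019). A nearly tight sum-of-squares lower bound for the planted clique problem. *SIAM J. Comput.* 48.

Berthet, Q. and Rigollet, P. (2013). Complexity theoretic lower bounds for sparse principal component detection. *COLT*.

Bertsimas, D., Cory-Wright, R. and Pauphilet, J. (2022). Solving large-scale sparse PCA to certifiable (near) optimality. *J. Mach. Learn. Res.* 23.

Boucheron, S., Lugosi, G. and Massart, P. (2013). *Concentration Inequalities*. Oxford Univ. Press.

Brennan, M. and Bresler, G. (2019). Optimal average-case reductions to sparse PCA. *COLT*.

Briët, J., Dadush, D. and Pokutta, S. (2015). On the existence of 0/1 polytopes with high semidefinite extension complexity. *Math. Program.* 153.

Brown-Cohen, J. and Raghavendra, P. (2020). Extended formulation lower bounds for refuting random CSPs. *SODA*.

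Cory-Wright, R. and Pauphilet, J. (2022). Sparse PCA with multiple components. Preprint.

Davidson, K. and Szarek, S. (2001). Local operator theory, random matrices and Banach spaces. In *Handbook of the Geometry of Banach Spaces* I.

Deshpande, Y. and Montanari, A. (2016). Sparse PCA via covariance thresholding. *J. Mach. Learn. Res.* 17.

Ding, Y., Kunisky, D., Wein, A. and Bandeira, A. (2024). Subexponential-time algorithms for sparse PCA. *Found. Comput. Math.* 24.

d'Orsi, T., Kothari, P., Novikov, G. and Steurer, D. (2020). Sparse PCA: algorithms, adversarial perturbations and certificates. *FOCS*.

Gouveia, J., Parrilo, P. and Thomas, R. (2013). Lifts of convex sets and cone factorizations. *Math. Oper. Res.* 38.

Gu, Q., Wang, Z. and Liu, H. (2014). Sparse PCA with oracle property. *NIPS*.

Hopkins, S., Kothari, P., Potechin, A., Raghavendra, P., Schramm, T. and Steurer, D. (2017). The power of sum-of-squares for detecting hidden structures. *FOCS*.

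Johnstone, I. and Lu, A. (2009). On consistency and sparsity for principal components analysis in high dimensions. *J. Amer. Statist. Assoc.* 104.

Koltchinskii, V. and Lounici, K. (2016). Asymptotics and concentration bounds for bilinear forms of spectral projectors of sample covariance. *Ann. Inst. Henri Poincaré Probab. Stat.* 52.

Kothari, P. and Lin, A. (2026). Exponential lower bounds on semidefinite programming relaxations for CSPs. arXiv:2612.02300.

Krauthgamer, R., Nadler, B. and Vilenchik, D. (2015). Do semidefinite relaxations solve sparse PCA up to the information limit? *Ann. Statist.* 43.

Kumar, S., Sarkar, P., Tian, K. and Zhang, P. (2026). Combinatorial sparse PCA beyond the spiked identity model. arXiv:2603.02607.

Lee, J., Raghavendra, P. and Steurer, D. (2015). Lower bounds on the size of semidefinite programming relaxations. *STOC*.

Lei, J. and Vu, V. (2015). Sparsistency and agnostic inference in sparse PCA. *Ann. Statist.* 43, 299–322.

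Lidl, R. and Niederreiter, H. (1997). *Finite Fields*, 2nd ed. Cambridge Univ. Press.

Ma, T. and Wigderson, A. (2015). Sum-of-squares lower bounds for sparse PCA. *NIPS*.

OpenAI (2026). Exponential PSD rank of positively shifted matching matrices. Preprint, github.com/openai/math.

Potechin, A. and Rajendran, G. (2022). Sub-exponential time sum-of-squares lower bounds for principal components analysis. *NeurIPS*.

Vu, V., Cho, J., Lei, J. and Rohe, K. (2013). Fantope projection and selection: a near-optimal convex relaxation of sparse PCA. *NIPS*.

Vu, V. and Lei, J. (2013). Minimax sparse principal subspace estimation in high dimensions. *Ann. Statist.* 41.

Wang, Z., Lu, H. and Liu, H. (2014). Tighten after relax: minimax-optimal sparse PCA in polynomial time. *NIPS*.
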